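\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simple non-exact algebras of self-similar actions]{Simple non-exact $C^*$-algebras of self-similar actions and their equilibrium states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the universal Cuntz--Pimsner algebra of a self-similar action can be simple without being nuclear, or even exact. Our first example comes from an automaton with nine states and nine letters. Its groupoid is minimal and non-amenable, yet its full and reduced $C^*$-algebras coincide. Our second example is a finitely presented simple $C^*$-algebra that contains the full $C^*$-algebra of a nonabelian free group. Each example has a unique KMS state, which is faithful and generates a hyperfinite factor. The main ingredient is that, for every prime $p$, the norm of the full $C^*$-algebra of a free group is determined by its finite $p$-group quotients. We also show that simplicity does not pass to product actions on $2$-graphs.
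\end{abstract}

\maketitle

\section{Introduction}

A self-similar group can be specified by a small table recording how each generator changes the first letter of a word, and which element acts on the remaining letters. Such tables describe some remarkably complicated groups, including Grigorchuk's first group of intermediate growth \cite{Gr} and the iterated monodromy groups of complex dynamics.

The same table is a list of relations between unitaries and isometries. Nekrashevych \cite{N1,N2} used it to attach a universal $C^*$-algebra $\OO(G,X)$ to a self-similar action of a group $G$ on the words over a finite alphabet $X$. His construction has been extended to actions on graphs \cite{EP,LRRW2} and on higher-rank graphs \cite{LY,ABRW}, and the equilibrium states of these algebras have been computed in increasing generality \cite{LRRW1,LRRW2,LY,ABRW}. A notable feature of the work of Afsar, Brownlowe, Ramagge and Whittaker \cite{ABRW} is that the actions are not required to be pseudo free.

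The basic structural question about $\OO(G,X)$ is whether it is simple, that is, whether all nonzero solutions of the relations generate the same $C^*$-algebra. There are two obstructions, both described by the groupoid of germs $\GG$ \cite{CEPSS}. One is the singular ideal of $C^*_r(\GG)$, which has been studied intensively \cite{CEPSS,GNSV,BGHL,Hu1}. In particular, Hume \cite{Hu2} has recently determined when $\OO(G,X)$ is both simple and nuclear. The other is the kernel of the map from $\OO(G,X)=C^*(\GG)$ onto $C^*_r(\GG)$, and the standard way to remove it is to assume amenability. For pseudo free actions there is no alternative, because simplicity then forces $G$ to be amenable (Proposition~\ref{prop:pseudofree}). This raises the question of whether a simple $\OO(G,X)$ is always nuclear. If it were, then the nuclear theory would be the whole story.

Non-amenable groupoids whose full and reduced $C^*$-algebras agree were found by Willett \cite{Wi}, using the construction of \cite{HLS}, and principal examples were found by Alekseev and Finn-Sell \cite{AF}. These groupoids are far from minimal, and their $C^*$-algebras have many ideals. A minimal groupoid that induces an exotic completion on an isotropy group has been constructed by Boldrini \cite{Bol}. The mechanism behind Willett's example is the theorem of Lubotzky and Shalom \cite{LS} that the norm of the full $C^*$-algebra of a free group is determined by the finite quotients of the group. Their theorem does not apply to self-similar actions, because a group acting on the words over a fixed alphabet only acts through finite groups with composition factors of bounded size. Moreover, a finite automaton has a fixed amount of memory with which to produce these quotients.

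We overcome both difficulties and answer the question in the negative. In Theorem~\ref{thm:main1} we exhibit an automaton with nine states and nine letters whose algebra $\OO(G,X)$ is simple and purely infinite, and contains the \emph{full} $C^*$-algebra of the free group of rank two. Thus $\OO(G,X)$ is not exact, and $\GG$ is a minimal non-amenable groupoid with $C^*(\GG)=C^*_r(\GG)$. In Theorem~\ref{thm:main2} we obtain the same conclusions for a self-similar action of a free group of rank four. The resulting algebra is universal for fourteen generators and finitely many polynomial relations with integer coefficients. We know of no earlier example of a finitely presented simple $C^*$-algebra that is not nuclear.

Our first step is of independent interest. Theorem~\ref{thm:p} shows that, for any fixed prime $p$, the finite $p$-group quotients suffice in the theorem of Lubotzky and Shalom, and it extends this to wreath products over free groups. The new idea is Lemma~\ref{lem:lift}: a suitable cyclic cover of degree $p$ removes a definite proportion of the errors from any approximate model of a finite quotient. The remaining reductions are approximation arguments of the kind used in \cite{LS,Bow,Ke}.

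The second step is to build a single automaton whose action detects every finite $2$-group quotient of $(\Z/2)^2\wr F$, where $F$ is free of rank two. Its transitions are elementary matrices with Fox derivatives as entries. They are reversible, so the automaton can perform arbitrarily long calculations in two registers and then restore those registers. This use of memory is inspired by Ben-Or and Cleve \cite{BC}. Finally, we adjoin a letter at which the automaton stops. Theorem~\ref{thm:simple} characterises simplicity in the presence of such a letter. Its proof combines Cuntz's argument \cite{Cu} with the idea, due to Dadarlat \cite{Da}, of building a simple inductive limit from a separating family of finite-dimensional representations.

Equilibrium states do not detect the failure of nuclearity. Proposition~\ref{prop:kms} shows that each of our examples has a unique KMS state, and that this state generates the same von Neumann algebra as the KMS state of a Cuntz algebra. In Section~\ref{sec:rank2} we pass to higher rank and consider the product of our automaton with itself, acting on a $2$-graph. Here the Cuntz--Pimsner algebra is not simple and its unique KMS state is not faithful. The proof rests on the negative solution of the Connes embedding problem \cite{JNVWY}.

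\section{Preliminaries}

\subsection{Self-similar actions and their $C^*$-algebras}
Let $X$ be a finite set with $|X|\geq2$. We write $X^n$ for the set of words of length $n$, $X^*$ for the set of finite words, and $X^\infty$ for the set of infinite words. Let $G$ be a countable group. Suppose that we have an action of $G$ on $X$ and a map $(g,x)\mapsto g|_x$ from $G\times X$ to $G$ such that
\begin{equation}\label{eq:cocycle}
(gh)|_x=g|_{h\cdot x}\,h|_x\quad\text{for } g,h\in G\text{ and }x\in X.
\end{equation}
Equivalently, we have a homomorphism $G\to G^X\rtimes\Sym(X)$. The rules $g\cdot(xw)=(g\cdot x)(g|_x\cdot w)$ and $g|_{xw}=(g|_x)|_w$ extend these maps to words. If the action on $X^*$ is faithful, then $(G,X)$ is a \emph{self-similar action}. This is the case of \cite[Section~3]{ABRW} in which the graph has rank one and a single vertex. The action is \emph{finite-state} if $\{g|_w:w\in X^*\}$ is finite for each $g$. It is \emph{pseudo free} if $g\cdot w=w$ and $g|_w=1$ imply $g=1$.

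The \emph{Cuntz--Pimsner algebra} $\OO(G,X)$ is the universal unital $C^*$-algebra generated by a unitary representation $u$ of $G$ and isometries $\{t_x:x\in X\}$ satisfying
\begin{equation}\label{eq:relations}
\sum_{x\in X}t_xt_x^*=1\quad\text{and}\quad u_gt_x=t_{g\cdot x}u_{g|_x}.
\end{equation}
For $w=x_1\cdots x_n$ we put $t_w:=t_{x_1}\cdots t_{x_n}$. The elements $t_vu_gt_w^*$ span a dense $*$-subalgebra, and
\begin{equation}\label{eq:refine}
t_vu_gt_w^*=\sum_{x\in X}t_{v(g\cdot x)}u_{g|_x}t_{wx}^*.
\end{equation}
The gauge action of the circle gives a dynamics $\sigma$ with $\sigma_r(t_x)=e^{ir}t_x$ and $\sigma_r(u_g)=u_g$. Averaging over the circle gives a faithful conditional expectation $\Phi$ with $\Phi(t_vu_gt_w^*)=\delta_{|v|,|w|}t_vu_gt_w^*$.

We write $\GG(G,X)$ for the groupoid of germs of the local homeomorphisms $w\xi\mapsto v(g\cdot\xi)$ of $X^\infty$. It is a minimal \'etale groupoid, which need not be Hausdorff, and $\OO(G,X)\cong C^*(\GG(G,X))$; see \cite{N2,EP}. The germ of $g$ at $\xi$ is a unit if and only if $g\cdot w=w$ and $g|_w=1$ for some prefix $w$ of $\xi$.

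\begin{definition}
We call $z\in X$ a \emph{stop letter} if $g\cdot z=z$ and $g|_z=1$ for all $g\in G$. We then write $X_0:=X\setminus\{z\}$. For $l\geq0$, the \emph{level representation} $\rho_l$ is the permutation representation of $G$ on $\ell^2(X_0^l)$.
\end{definition}

\subsection{Full group $C^*$-algebras}
Throughout, $C^*(G)$ is the full group $C^*$-algebra. A family of unitary representations of $G$ is \emph{separating} if its direct sum is faithful on $C^*(G)$. If $H$ is a subgroup of $G$, then $C^*(H)$ embeds in $C^*(G)$, and there is a conditional expectation onto $C^*(H)$ that kills the group elements outside $H$ \cite[Section~2.5]{BO}. The full $C^*$-algebra of a nonabelian free group is not exact, and subalgebras of exact algebras are exact; see \cite{Wa} and \cite[Sections~2.3 and~3.7]{BO}.

\begin{lemma}\label{lem:limit}
Let $\pi$ and $\pi_n$ be unitary representations of $G$ on $H$ and $H_n$, and let $V_n:H\to H_n$ be isometries. Suppose that $\|\pi_n(g)V_n\xi-V_n\pi(g)\xi\|\to0$ for all $\xi\in H$ and all $g$ in a generating set for $G$. Then $\|\pi(c)\|\leq\sup_n\|\pi_n(c)\|$ for all $c\in\C G$.
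\end{lemma}

\begin{proof}
The elements $g$ for which the convergence holds for every $\xi$ form a subgroup, and this must be $G$. Hence $\|\pi(c)\xi\|=\lim_n\|\pi_n(c)V_n\xi\|$.
\end{proof}

\subsection{Free differential calculus}\label{subsec:fox}
Let $F$ be the free group on $S=\{a,b\}$, and let $R:=\F_2[F]$ be its group ring over the field with two elements. We write $\varepsilon:R\to\F_2$ for the augmentation and $I$ for its kernel. The \emph{Fox derivatives} \cite{Fox} are the linear maps $\partial_s:R\to R$, for $s\in S$, such that $\partial_s1=0$, $\partial_sr=\delta_{s,r}$ for $r\in S$, and
\begin{equation}\label{eq:leibniz}
\partial_s(fh)=(\partial_sf)\varepsilon(h)+f\,\partial_sh\quad\text{for }f,h\in R.
\end{equation}
They satisfy
\begin{equation}\label{eq:fox}
f=\varepsilon(f)+\sum_{s\in S}(\partial_sf)(s-1)\quad\text{for } f\in R.
\end{equation}
We also recall that if $P$ is a finite $2$-group, then the augmentation ideal of $\F_2[P]$ is nilpotent.

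\section{Approximation of representations by finite $p$-groups}\label{sec:p}

In this section $p$ is a prime, $F$ is the free group on a finite set $S$, and $E$ is a finite abelian group. We write $G:=E\wr F=(\bigoplus_FE)\rtimes F$, and identify $E$ with the summand at the identity. A unitary representation $\pi$ of $G$ is then the same as a pair of representations of $E$ and $F$ such that the groups $\pi(g)\pi(E)\pi(g)^*$, for $g\in F$, commute with one another. Each quotient $P$ of $F$ gives a quotient $E\wr P$ of $G$.

\begin{thm}\label{thm:p}
The unitary representations of $G=E\wr F$ that factor through $E\wr P$, for some finite $p$-group quotient $P$ of $F$, form a separating family. In particular, taking $E$ trivial, the representations of $F$ whose image is a finite $p$-group are separating.
\end{thm}

We prove Theorem~\ref{thm:p} after three lemmas. The first contains the main idea. By an \emph{$F$-set of $p$-type} we mean a nonempty finite $F$-set $Z$ such that the image of $F$ in $\Sym(Z)$ is a $p$-group.

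\begin{lemma}\label{lem:lift}
Let $\Sigma$ be a nontrivial finite group generated by its elements of order $p$. Let $\tau_s\in\Sigma$ for $s\in S$, and let $\delta>0$. Then there are an $F$-set $Z$ of $p$-type and a function $f:Z\to\Sigma$ such that $f(sx)=\tau_sf(x)$ for all but at most $\delta|Z|$ of the pairs $(s,x)\in S\times Z$.
\end{lemma}

\begin{proof}
Let $C$ be the set of elements of order $p$ in $\Sigma$, let $\ell$ be the word length with respect to $C$, and let $L$ be the maximum of $\ell$. Since $C$ is invariant under conjugation, so is $\ell$. Given an $F$-set $Z$ of $p$-type and $f:Z\to\Sigma$, define
\[
h(s,x):=f(sx)^{-1}\tau_sf(x)\quad\text{and}\quad D(Z,f):=\frac1{|Z|}\sum_{(s,x)\in S\times Z}\ell(h(s,x)).
\]
It suffices to make $D(Z,f)\leq\delta$. We can start from a one-point set, so it is enough to construct from each $(Z,f)$ a pair $(Z',f')$ with
\begin{equation}\label{eq:decay}
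D(Z',f')\leq\Big(1-\frac1{L|C|}\Big)D(Z,f).
\end{equation}

At least $|Z|D(Z,f)/L$ pairs have $h(s,x)\neq1$. For each such pair there is $\iota\in C$ with $\ell(\iota^{-1}h(s,x))=\ell(h(s,x))-1$. Hence a single $\iota\in C$ has this property on a set $B\subseteq S\times Z$ with $|B|\geq|Z|D(Z,f)/(L|C|)$. Put $Z':=Z\times\Z/p$, and define
\[
s(x,i):=\big(sx,\,i+1_B(s,x)\big)\quad\text{and}\quad f'(x,i):=f(x)\iota^i.
\]
Since $F$ is free, this defines an action on $Z'$. If $P$ is the image of $F$ in $\Sym(Z)$, then the image of $F$ in $\Sym(Z')$ lies in $(\Z/p)^Z\rtimes P$, so $Z'$ is of $p$-type. The new error function is
\[
h'(s,(x,i))=\iota^{-i}\big(\iota^{-1_B(s,x)}h(s,x)\big)\iota^{i},
\]
and it has length $\ell(h(s,x))-1_B(s,x)$. Thus $D(Z',f')=D(Z,f)-|B|/|Z|$, which gives \eqref{eq:decay}.
\end{proof}

For $c\in\C G$, let $\|c\|_{(p)}$ be the supremum of the norms of $c$ in the representations of Theorem~\ref{thm:p}. We call a representation $\pi$ \emph{approximable} if $\|\pi(c)\|\leq\|c\|_{(p)}$ for all $c\in\C G$. Approximability passes to subrepresentations, to direct sums, and to limits in the sense of Lemma~\ref{lem:limit}. We have to show that every representation is approximable.

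A \emph{coloured space} consists of a standard $\sigma$-finite measure space $(Y,\mu)$, non-singular automorphisms $T_s$ of $Y$ for $s\in S$, and a measurable function $\chi$ from $Y$ to the dual group $\widehat E$. Let $\omega_s:=d(T_s)_*\mu/d\mu$. The formulas
\[
(\pi_Y(s)\xi)(y)=\omega_s(y)^{1/2}\xi(T_s^{-1}y)\quad\text{and}\quad(\pi_Y(\lambda)\xi)(y)=\chi(y)(\lambda)\,\xi(y),
\]
for $s\in S$ and $\lambda\in E$, define a representation $\pi_Y$ of $G$ on $L^2(Y,\mu)$, because the conjugates of $\pi_Y(\lambda)$ are multiplication operators. We give finite sets the counting measure.

\begin{lemma}\label{lem:finite}
If $\Omega$ is a finite coloured space, then $\pi_\Omega$ is approximable.
\end{lemma}

\begin{proof}
After replacing $\Omega$ by a large even number of copies of itself, we may assume that $|\Omega|\geq\max\{5,p\}$ and that each $T_s$ is an even permutation. The group $\Sigma:=\Alt(\Omega)$ is simple and has order divisible by $p$, so it is generated by its elements of order $p$. Fix $\delta>0$, and take $(Z,f)$ from Lemma~\ref{lem:lift} with $\tau_s=T_s$.

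Make $Z\times\Omega$ into a coloured space by letting $F$ act on the first coordinate only, and giving $(x,y)$ the colour $\chi(f(x)y)$. The representation $\pi':=\pi_{Z\times\Omega}$ factors through $E\wr P$, where $P$ is the image of $F$ in $\Sym(Z)$. Define an isometry $V:\ell^2(\Omega)\to\ell^2(Z\times\Omega)$ by
\[
(V\xi)(x,y):=|Z|^{-1/2}\xi(f(x)y).
\]
Then $V$ intertwines the two representations of $E$. For $s\in S$ we have
\[
\big(\pi'(s)V\xi-V\pi_\Omega(s)\xi\big)(sx,y)=|Z|^{-1/2}\big(\xi(f(x)y)-\xi(T_s^{-1}f(sx)y)\big),
\]
and this vanishes whenever $f(sx)=T_sf(x)$. Hence $\|\pi'(s)V\xi-V\pi_\Omega(s)\xi\|^2\leq4\delta\|\xi\|^2$. Now let $\delta\to0$ and apply Lemma~\ref{lem:limit}.
\end{proof}

\begin{lemma}\label{lem:nonsingular}
If $(Y,\mu)$ is a coloured space, then $\pi_Y$ is approximable.
\end{lemma}

\begin{proof}
First suppose that $Y=[0,\infty)$ with Lebesgue measure, and that each $T_s$ preserves the measure. Let $\mathcal D_n$ be the partition of $[0,2^n)$ into intervals of length $2^{-n}$. An \emph{$n$-permutation} is a map that permutes the members of $\mathcal D_n$ by translations and fixes $[2^n,\infty)$ pointwise. It is also an $m$-permutation for every $m\geq n$.

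Each $\pi_Y(s)$ is a strong limit of unitaries induced by such maps. Indeed, fix $n$ and $\delta>0$. The sets $T_sJ$, for $J\in\mathcal D_n$, are disjoint and have measure $2^{-n}$. For large $m$ there are therefore disjoint unions $J'$ of members of $\mathcal D_m$ with $\mu(J')=2^{-n}$ and $\mu(J'\triangle T_sJ)<\delta$. Some $m$-permutation carries every $J$ onto $J'$. Since the linear spans of $\{1_J:J\in\mathcal D_n\}$ increase to a dense subspace, the assertion follows.

We also choose colourings $\chi_n$ that are constant on the members of $\mathcal D_n$, are trivial on $[2^n,\infty)$, and converge to $\chi$ in measure on bounded sets. In this way we obtain representations $\pi_n$ of $G$, coming from $n$-permutations and $\chi_n$, that converge strongly to $\pi_Y$ on $S\cup E$. Each $\pi_n$ is the direct sum of a multiple of the representation of a finite coloured space and a multiple of the trivial representation. So $\pi_Y$ is approximable by Lemmas~\ref{lem:finite} and~\ref{lem:limit}.

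For general $Y$ we use the Maharam extension. Give $\widetilde Y:=Y\times\R$ the measure $\mu\times e^r\,dr$ and the colouring $(y,r)\mapsto\chi(y)$, and put
\[
\widetilde T_s^{-1}(y,r):=\big(T_s^{-1}y,\;r-\ln\omega_s(y)\big).
\]
These maps preserve the measure, and $\widetilde Y$ is isomorphic to $[0,\infty)$ modulo null sets. Hence $\pi_{\widetilde Y}$ is approximable. The isometries
\[
(V_n\xi)(y,r):=n^{-1/2}e^{-r/2}1_{[0,n]}(r)\,\xi(y)
\]
intertwine the representations of $E$, and for $s\in S$ we have
\[
\big\|\pi_{\widetilde Y}(s)V_n\xi-V_n\pi_Y(s)\xi\big\|^2=\int_Y|(\pi_Y(s)\xi)(y)|^2\min\Big\{2,\frac{2|\ln\omega_s(y)|}{n}\Big\}\,d\mu(y).
\]
This tends to zero by dominated convergence, so Lemma~\ref{lem:limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Since $C^*(G)$ is separable, it suffices to show that every representation $\pi$ on a separable Hilbert space $H$ is approximable. We may replace $\pi$ by a countably infinite multiple. The abelian von Neumann algebra $\mathcal A:=\pi(\bigoplus_FE)''$ then has uniform infinite multiplicity. So we may assume that $H=L^2(Y,\mu;\ell^2)$ for a standard probability space $(Y,\mu)$, and that $\mathcal A=L^\infty(Y,\mu)$. The restriction of $\pi$ to $E$ is given by a measurable function $\chi:Y\to\widehat E$.

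For $s\in S$, conjugation by $\pi(s)$ is an automorphism of $\mathcal A$, and hence is induced by a non-singular automorphism $T_s$ of $Y$. Thus $Y$ is a coloured space. The unitary $\pi(s)(\pi_Y(s)\otimes1)^*$ commutes with $\mathcal A$ and so is decomposable. Therefore
\begin{equation}\label{eq:decomp}
(\pi(s)\xi)(y)=\omega_s(y)^{1/2}c_s(y)\,\xi(T_s^{-1}y)
\end{equation}
for a measurable function $c_s$ from $Y$ to the unitary group of $\ell^2$.

Any other choice of the functions $c_s$ in \eqref{eq:decomp} also gives a representation of $G$, because $F$ is free and the conjugates of $\pi(E)$ remain in $\mathcal A$. The unitary group of $\ell^2$ is separable and metrisable in the strong topology, and the union of the finite-dimensional unitary groups $U(k)$ is dense in it. So each $c_s$ is a pointwise limit of simple functions with values in this union, and the corresponding operators converge strongly by dominated convergence. By Lemma~\ref{lem:limit}, we may assume that all the $c_s$ take values in a single $U(k)$. Then $\pi$ is the direct sum of a multiple of $\pi_Y$ and a representation $\pi_1$ on $L^2(Y,\mu;\C^k)$ given by \eqref{eq:decomp}.

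Let $Y'$ be the product of $Y$ with the unit sphere of $\C^k$, the sphere carrying its invariant probability measure. Colour $(y,v)$ by $\chi(y)$, and let $s$ act by $(y,v)\mapsto(T_sy,c_s(T_sy)v)$. The isometry that sends $\xi$ to the function $(y,v)\mapsto\sqrt k\,\langle\xi(y),v\rangle$ embeds $\pi_1$ in $\pi_{Y'}$. Both $\pi_Y$ and $\pi_{Y'}$ are approximable by Lemma~\ref{lem:nonsingular}, and hence so is $\pi$.
\end{proof}

\section{An automaton with separating level representations}\label{sec:automaton}

We return to the notation of Section~\ref{subsec:fox}, so that $F$ is free on $S=\{a,b\}$ and $R=\F_2[F]$. Let $R^2$ be the free left $R$-module with basis $\alpha_1,\alpha_2$, and let
\[
G:=R^2\rtimes F\cong(\Z/2)^2\wr F.
\]
We write elements of $G$ as $\gamma=(m,g)$ with $m=m_1\alpha_1+m_2\alpha_2$, so that the product is $(m,g)(m',g')=(m+gm',gg')$. We regard $R^2$ and $F$ as subgroups of $G$. Our alphabet is
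\[
X:=X_0\sqcup\{z\},\quad\text{where}\quad X_0:=S\times\{1,2\}\times\F_2.
\]
For $\gamma=(m,g)$ and $x=(s,i,e)\in X_0$, define
\begin{equation}\label{eq:action}
\begin{aligned}
\gamma\cdot x&:=\big(s,\,i,\,e+\varepsilon(m_i)\big),\\
\gamma|_x&:=\big(m+\partial_s(m_i+eg)\,\alpha_{3-i},\;g\big).
\end{aligned}
\end{equation}
We also put $\gamma\cdot z:=z$ and $\gamma|_z:=1$.

\begin{thm}\label{thm:automaton}
These formulas define a finite-state self-similar action $(G,X)$, generated by an automaton with nine states. The letter $z$ is a stop letter, and the level representations form a separating family for $G$.
\end{thm}

We need three lemmas. Until the end of the section we do not assume that the action on words is faithful.

\begin{lemma}\label{lem:welldefined}
The formulas \eqref{eq:action} define an action of $G$ on $X_0$ and satisfy \eqref{eq:cocycle}. Moreover, $(\gamma|_x)|_x=\gamma$ for all $\gamma\in G$ and $x\in X_0$.
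\end{lemma}

\begin{proof}
Let $\gamma=(m,g)$, $\gamma'=(m',g')$ and $x=(s,i,e)$. We have an action because $\varepsilon(m_i+gm_i')=\varepsilon(m_i)+\varepsilon(m_i')$. Both $(\gamma\gamma')|_x$ and $\gamma|_{\gamma'\cdot x}\,\gamma'|_x$ have the form $(m+gm'+f\alpha_{3-i},gg')$. For the first, \eqref{eq:leibniz} gives
\begin{align*}
f&=\partial_s(m_i+gm_i'+egg')\\
&=\partial_sm_i+\varepsilon(m_i')\partial_sg+g\,\partial_sm_i'+e\,\partial_sg+eg\,\partial_sg'.
\end{align*}
For the second, we have
\[
f=\partial_s\big(m_i+(e+\varepsilon(m_i'))g\big)+g\,\partial_s(m_i'+eg'),
\]
which is the same element. Finally, restriction at $x$ leaves $m_i$ and $g$ unchanged, and adds a function of these two to $m_{3-i}$. Since $R$ has characteristic two, doing this twice has no effect.
\end{proof}

\begin{lemma}\label{lem:cofinal}
Let $n\geq1$. If $\gamma=(m,g)$ fixes every word in $X_0^n$, then $m_1$, $m_2$ and $g-1$ belong to $I^n$.
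\end{lemma}

\begin{proof}
If $\gamma$ fixes every letter, then $\varepsilon(m_1)=\varepsilon(m_2)=0$. Since $g-1\in I$, this proves the case $n=1$. Assume the result for $n$, and suppose that $\gamma$ fixes every word in $X_0^{n+1}$. Then $\gamma$ and all the elements $\gamma|_x$, for $x\in X_0$, fix every word in $X_0^n$. Hence both $m_{3-i}$ and $m_{3-i}+\partial_s(m_i+eg)$ belong to $I^n$, for all $s$, $i$ and $e$. Taking $e=0$ and then $e=1$ shows that $\partial_sm_i\in I^n$ and $\partial_sg\in I^n$. Since $\varepsilon(m_i)=0$ and $\varepsilon(g)=1$, formula \eqref{eq:fox} gives $m_i\in I^{n+1}$ and $g-1\in I^{n+1}$.
\end{proof}

\begin{lemma}\label{lem:oneword}
For each $n\geq1$ there is a word $w\in X_0^*$ such that every element of $G$ that fixes $w$ fixes all the words in $X_0^n$.
\end{lemma}

\begin{proof}
Write $\overline v$ for the word $v$ read backwards. Repeated use of the last assertion of Lemma~\ref{lem:welldefined} shows that $\gamma|_{v\overline v}=\gamma$ for all $\gamma\in G$ and $v\in X_0^*$. List the words in $X_0^n$ as $v_1,\dots,v_r$, and put $w:=v_1\overline{v_1}\,v_2\overline{v_2}\cdots v_r\overline{v_r}$. Then
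\[
\gamma\cdot w=\big(\gamma\cdot(v_1\overline{v_1})\big)\big(\gamma\cdot(v_2\overline{v_2})\big)\cdots\big(\gamma\cdot(v_r\overline{v_r})\big).
\]
So if $\gamma$ fixes $w$, then it fixes each $v_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:automaton}]
Let $P$ be a finite $2$-group quotient of $F$, and let $Q:=\F_2[P]^2\rtimes P\cong(\Z/2)^2\wr P$. Choose $n$ such that $I^n$ maps to zero in $\F_2[P]$, and take $w$ from Lemma~\ref{lem:oneword}. By Lemma~\ref{lem:cofinal}, the stabiliser of $w$ lies in the kernel of $G\to Q$. The finite orbit $G\cdot w$ therefore maps equivariantly onto $Q$. It follows that $\rho_{|w|}$ contains the regular representation of $Q$, and hence every irreducible representation of $Q$. By Theorem~\ref{thm:p}, the level representations are separating. In particular, the action on $X^*$ is faithful.

For $\lambda\in\F_2\alpha_1+\F_2\alpha_2$ and $r\in S$, the formulas \eqref{eq:action} become
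\[
(\lambda,r)\cdot(s,i,e)=(s,i,e+\lambda_i)\quad\text{and}\quad(\lambda,r)|_{(s,i,e)}=(\lambda+e\,\delta_{s,r}\,\alpha_{3-i},\,r).
\]
So these eight elements and the identity form a set that is closed under restriction. They are the states of our automaton, and they generate $G$. By \eqref{eq:cocycle}, every restriction of a product of $n$ states and inverses of states is again such a product. Hence the action is finite-state.
\end{proof}

\section{A characterisation of simplicity for actions with a stop letter}

Recall that a unital $C^*$-algebra $A\neq\C$ is simple and purely infinite if and only if, for every nonzero positive $h\in A$, there is $d\in A$ with $d^*hd=1$.

\begin{thm}\label{thm:simple}
Let $(G,X)$ be any self-similar action with a stop letter $z$. The following are equivalent.
\begin{enumerate}
\item The level representations form a separating family for $G$.
\item The algebra $\OO(G,X)$ is simple, and $u$ induces an injective homomorphism $C^*(G)\to\OO(G,X)$.
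\end{enumerate}
If these conditions hold, then $\OO(G,X)$ is purely infinite.
\end{thm}

\begin{proof}
Let $W$ be the set of infinite words that are eventually equal to $z$. The formulas $\pi(t_x)\delta_\xi=\delta_{x\xi}$ and $\pi(u_g)\delta_\xi=\delta_{g\cdot\xi}$ define a representation $\pi$ of $\OO(G,X)$ on $\ell^2(W)$. Each element of $W$ is uniquely of the form $wz\xi$ with $w\in X_0^*$, and $g\cdot(wz\xi)=(g\cdot w)z\xi$. So $\pi\circ u$ is a direct sum of copies of the $\rho_l$, and every $\rho_l$ occurs. If (2) holds, then $\pi$ is faithful, and (1) follows.

Now assume (1). Then $\pi\circ u$ is faithful on $C^*(G)$, so we may regard $C^*(G)$ as a subalgebra of $\OO(G,X)$. For each $n$, the map
\begin{equation}\label{eq:matrix}
M_{X^n}(C^*(G))\to\OO(G,X),\qquad B\mapsto\sum_{v,v'\in X^n}t_vB_{v,v'}t_{v'}^*,
\end{equation}
is then an injective homomorphism.

Let $h\in\OO(G,X)$ be positive and nonzero. Since $\Phi$ is faithful, we can scale $h$ so that $\|\Phi(h)\|=1$. Choose a positive element $h_0$ in the span of the $t_vu_gt_{v'}^*$ with $\|h-h_0\|<1/4$. By \eqref{eq:refine}, there is $n\geq1$ such that $\Phi(h_0)$ is the image under \eqref{eq:matrix} of a matrix $B$ over $\C G$, and $h_0-\Phi(h_0)$ is a linear combination of terms
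\begin{equation}\label{eq:offdiag}
t_vu_gt_{v'}^*\quad\text{with}\quad|v|\neq|v'|\ \text{ and }\ |v|,|v'|\leq n.
\end{equation}
The matrix $B$ is positive, and $\|B\|>3/4$. By (1), there are $l\geq0$ and a unit vector $\eta\in\ell^2(X^n\times X_0^l)$ such that
\[
\theta:=\big\langle(\id\otimes\rho_l)(B)\eta,\eta\big\rangle>3/4.
\]
Fix $x_0\in X_0$, let $\nu$ be the word $z^nx_0$, and define
\[
V:=\sum_{v\in X^n}\sum_{w\in X_0^l}\eta(v,w)\,t_{vw\nu}.
\]
The words $vw\nu$ are distinct and have the same length, so $V$ is an isometry. Since $\nu$ begins with $z$, we have $u_gt_{w\nu}=t_{(g\cdot w)\nu}$. It follows that $V^*\Phi(h_0)V=\theta1$.

We claim that $V^*t_vu_gt_{v'}^*V=0$ for every term as in \eqref{eq:offdiag}. Let $\zeta$ and $\zeta'$ be two of the words occurring in $V$. Since $|v'|\leq n$, the element $t_vu_gt_{v'}^*t_{\zeta'}$ is either zero or equal to $t_{\zeta''}$, where $\zeta''$ ends in $\nu$ and has length $|\zeta|+|v|-|v'|$. The product $t_\zeta^*t_{\zeta''}$ vanishes unless one of $\zeta$ and $\zeta''$ is a prefix of the other. The last letter of the shorter word is $x_0$. The letter in the same position of the longer word is between $1$ and $n$ places before its last letter, and so is $z$. This proves the claim.

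We now have $V^*h_0V=\theta1$, and hence $\|V^*hV-\theta1\|<1/4$. So $V^*hV$ is invertible, and $d:=V(V^*hV)^{-1/2}$ satisfies $d^*hd=1$. Thus $\OO(G,X)$ is simple and purely infinite.
\end{proof}

\section{KMS states for actions with a stop letter}

Write $d:=|X|$. The isometries $t_x$ generate a unital copy of the Cuntz algebra $\OO_d$ in $\OO(G,X)$. The dynamics $\sigma$ has exactly one KMS state $\omega$ on $\OO_d$. It occurs at inverse temperature $\ln d$ and satisfies $\omega(t_vt_w^*)=\delta_{v,w}d^{-|v|}$ \cite{OP}, and $\pi_\omega(\OO_d)''$ is the hyperfinite factor of type $\mathrm{III}_{1/d}$ \cite{Iz}. We also use that a KMS state extends to a faithful normal KMS state on the von Neumann algebra of its GNS representation \cite[Section~5.3.1]{BR}.

For finite-state actions, the existence and uniqueness in the next result are known \cite{LRRW1,ABRW}. A stop letter makes that hypothesis unnecessary.

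\begin{prop}\label{prop:kms}
Let $(G,X)$ be a self-similar action with a stop letter $z$. Then $(\OO(G,X),\sigma)$ has exactly one KMS state $\phi$. It occurs at inverse temperature $\ln d$, and
\[
\pi_\phi(\OO(G,X))''=\pi_\phi(\OO_d)''
\]
is the hyperfinite factor of type $\mathrm{III}_{1/d}$.
\end{prop}

\begin{proof}
The projections $q_w:=t_{wz}t_{wz}^*$, for $w\in X_0^*$, are mutually orthogonal, and
\[
\sum_{w\in X_0^*}\omega(q_w)=\sum_{n=0}^\infty(d-1)^nd^{-n-1}=1.
\]
Suppose that $\phi$ is a KMS state of $\OO(G,X)$. It restricts to $\omega$, so its inverse temperature is $\ln d$. Since its normal extension is faithful, $\sum_w\pi_\phi(q_w)=1$ in the strong topology. Therefore
\begin{equation}\label{eq:strong}
\pi_\phi(u_g)=\sum_{w\in X_0^*}\pi_\phi\big(t_{(g\cdot w)z}t_{wz}^*\big).
\end{equation}
This gives the equality of von Neumann algebras. It follows that the GNS vector is cyclic for $\OO_d$, so that $\pi_\phi$ restricts to $\pi_\omega$. By \eqref{eq:strong}, the state $\phi$ is determined by $\omega$.

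For existence, define $U_g\in\pi_\omega(\OO_d)''$ by the right-hand side of \eqref{eq:strong}, with $\pi_\omega$ in place of $\pi_\phi$. Then $U$ is a unitary representation of $G$. Separating the words $wz$ according to their first letter shows that $U_g\pi_\omega(t_x)=\pi_\omega(t_{g\cdot x})U_{g|_x}$ for all $x\in X$. Each $U_g$ is fixed by the extended dynamics. So there is an equivariant homomorphism $\OO(G,X)\to\pi_\omega(\OO_d)''$, and its composition with the extension of $\omega$ is a KMS state.
\end{proof}

\section{Main results for $\OO(G,X)$}

We can now assemble our two examples.

\begin{thm}\label{thm:main1}
Let $(G,X)$ be the finite-state self-similar action of Section~\ref{sec:automaton}.
\begin{enumerate}
\item The universal algebra $\OO(G,X)$ is simple and purely infinite. It contains $C^*(G)$, and hence the full $C^*$-algebra of the free group $F$. In particular, it is not exact.
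\item The groupoid $\GG=\GG(G,X)$ is minimal and not amenable, and the canonical map $C^*(\GG)\to C^*_r(\GG)$ is an isomorphism.
\item The unique KMS state of $(\OO(G,X),\sigma)$ is faithful, and it generates the hyperfinite factor of type $\mathrm{III}_{1/9}$.
\end{enumerate}
\end{thm}

\begin{proof}
Part~(1) follows from Theorems~\ref{thm:automaton} and~\ref{thm:simple}, because $C^*(F)$ is not exact. For (2), note that $C^*_r(\GG)$ is a nonzero quotient of the simple algebra $C^*(\GG)$. Let $x:=(a,1,0)$. By \eqref{eq:action}, we have
\begin{equation}\label{eq:fixed}
g\cdot x=x\quad\text{and}\quad g|_x=g\quad\text{for all }g\in F.
\end{equation}
So $F$ embeds in the isotropy group of $\GG$ at the point $xxx\cdots$, and $\GG$ is not amenable. For (3) we apply Proposition~\ref{prop:kms}. The representation $\pi_\phi$ is faithful by simplicity, and the normal extension of $\phi$ is faithful, so $\phi$ is faithful.
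\end{proof}

The group $G$ is not finitely presented. To obtain a finitely presented algebra we pass to a free group and add one letter. Let $\Gamma$ be the free group on four generators, which we also call $a,b,\alpha_1,\alpha_2$, and regard $F$ as the subgroup generated by $a$ and $b$. Let $\kappa:\Gamma\to F$ be the injective homomorphism given by
\[
\kappa(a)=a,\qquad\kappa(b)=bab^{-1},\qquad\kappa(\alpha_1)=b^2ab^{-2},\qquad\kappa(\alpha_2)=b^3ab^{-3}.
\]
Put $Y:=X\sqcup\{y\}$. For $r\in\{a,b\}$, $j\in\{1,2\}$ and $(s,i,e)\in X_0$, define
\begin{equation}\label{eq:free}
\begin{aligned}
r\cdot(s,i,e)&:=(s,i,e),&r|_{(s,i,e)}&:=\begin{cases}\alpha_{3-i}\,r&\text{if $s=r$ and $e=1$}\\ r&\text{otherwise,}\end{cases}\\
\alpha_j\cdot(s,i,e)&:=(s,i,e+\delta_{i,j}),\quad&\alpha_j|_{(s,i,e)}&:=\alpha_j.
\end{aligned}
\end{equation}
Let each generator $\gamma$ fix $y$ and $z$, with $\gamma|_y:=\kappa(\gamma)$ and $\gamma|_z:=1$. Since $\Gamma$ is free, these formulas extend to a homomorphism $\Gamma\to\Gamma^Y\rtimes\Sym(Y)$.

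\begin{thm}\label{thm:main2}
The pair $(\Gamma,Y)$ is a self-similar action. The algebra $\OO(\Gamma,Y)$ is the universal unital $C^*$-algebra generated by four unitaries $u_a,u_b,u_{\alpha_1},u_{\alpha_2}$ and ten isometries $\{t_x:x\in Y\}$, subject to $\sum_xt_xt_x^*=1$ and the forty relations
\[
u_\gamma t_x=t_{\gamma\cdot x}u_{\gamma|_x}\quad\text{for }\gamma\in\{a,b,\alpha_1,\alpha_2\}\text{ and }x\in Y.
\]
It is simple and purely infinite, it contains $C^*(\Gamma)$, and it is not exact. Its unique KMS state is faithful and generates the hyperfinite factor of type $\mathrm{III}_{1/10}$.
\end{thm}

In the relations, $u_{\gamma|_x}$ stands for the corresponding word in the four unitaries and their adjoints.

\begin{proof}
Let $q:\Gamma\to G$ send each generator to the element of $G$ with the same name. It restricts to the identity on $F$. Comparing \eqref{eq:free} with \eqref{eq:action} shows that
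\[
\gamma\cdot x=q(\gamma)\cdot x\quad\text{and}\quad q(\gamma|_x)=q(\gamma)|_x\quad\text{for all }x\in X
\]
whenever $\gamma$ is a generator. By \eqref{eq:cocycle}, the same holds for all $\gamma\in\Gamma$. Similarly, $z$ is a stop letter, and $\gamma|_y=\kappa(\gamma)$ for all $\gamma$. Hence
\[
\gamma\cdot(yw)=y\,(\kappa(\gamma)\cdot w)\quad\text{for }w\in X_0^*,
\]
where $\kappa(\gamma)\in F$ acts as an element of $G$. So the level representations of $\Gamma$ contain all the representations $\rho_l\circ\kappa$. Since $\kappa$ induces an embedding of $C^*(\Gamma)$ in $C^*(G)$, Theorem~\ref{thm:automaton} shows that they are separating. In particular, the action of $\Gamma$ is faithful.

Any four unitaries define a representation of $\Gamma$. By \eqref{eq:cocycle}, the elements $\gamma$ that satisfy the second relation in \eqref{eq:relations} for every $x$ form a subgroup. This gives the presentation. The remaining assertions follow from Theorem~\ref{thm:simple} and Proposition~\ref{prop:kms}, as in Theorem~\ref{thm:main1}.
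\end{proof}

Neither action is pseudo free. The following standard argument shows that this is unavoidable.

\begin{prop}\label{prop:pseudofree}
Let $(G,X)$ be any pseudo free self-similar action. If $\OO(G,X)$ is simple, then $G$ is amenable.
\end{prop}

\begin{proof}
By pseudo freeness, no germ of an element $g\neq1$ is a unit. So $G$ acts freely on the arrows of $\GG(G,X)$ by left multiplication, and each regular representation of the groupoid restricts to a multiple of the regular representation of $G$. There is also a representation of $\OO(G,X)$ on $L^2(X^\infty)$, for the uniform Bernoulli measure, in which $u_gf=f\circ g^{-1}$ and $(t_xf)(x'\xi)=|X|^{1/2}\delta_{x,x'}f(\xi)$. The constant functions are fixed by $G$. If $\OO(G,X)$ is simple, then both representations are faithful. So the regular representation of $G$ weakly contains the trivial one, and $G$ is amenable.
\end{proof}

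\begin{remark}
The groupoid in Theorem~\ref{thm:main1} is not Hausdorff: a nontrivial element of $F$ has a unit germ at each point $x^nzz\cdots$, but not at the limit $xxx\cdots$. The action in Theorem~\ref{thm:main2} is not finite-state, since the elements $b|_{y^n}=\kappa^n(b)$ are distinct. We do not know whether there is a self-similar example with a Hausdorff groupoid, or a finite-state example whose algebra is finitely presented.
\end{remark}

\section{Examples on higher-rank graphs}\label{sec:rank2}

Let $(G,X)$ be the action of Section~\ref{sec:automaton}, and write $\OO:=\OO(G,X)$. The monoid $\Lambda:=X^*\times X^*$ is a $2$-graph with one vertex. The formulas
\[
(g,h)\cdot(v,w):=(g\cdot v,h\cdot w)\quad\text{and}\quad(g,h)|_{(v,w)}:=(g|_v,h|_w)
\]
define a finite-state self-similar action of $G\times G$ on $\Lambda$ in the sense of \cite{ABRW}. By \cite[Section~6]{ABRW}, the algebra $\OO(G\times G,\Lambda)$ is universal for a unitary representation $u$ and a Cuntz--Krieger $\Lambda$-family $t$ with $u_\gamma t_\lambda=t_{\gamma\cdot\lambda}u_{\gamma|_\lambda}$. The same description applies to the subgroup $G\times\{1\}$.

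\begin{thm}\label{thm:rank2}
\begin{enumerate}
\item The algebra $\OO(G\times\{1\},\Lambda)\cong\OO\otimes\OO_9$ is simple and not exact.
\item The algebra $\OO(G\times G,\Lambda)\cong\OO\otimes_{\max}\OO$ is not simple.
\end{enumerate}
\end{thm}

To prove the second assertion we need one more lemma.

\begin{lemma}\label{lem:retract}
There is a unital completely positive map $\Psi:\OO\to C^*(F)$ that restricts to the identity on $C^*(F)\subseteq\OO$.
\end{lemma}

\begin{proof}
Let $x:=(a,1,0)$, and let $E_F:C^*(G)\to C^*(F)$ be the conditional expectation. Write $\mathcal B_n$ for the range of \eqref{eq:matrix}. By \eqref{eq:refine}, these algebras increase, and their union is dense in $\Phi(\OO)$. Define a unital completely positive map $\Psi_n:\mathcal B_n\to C^*(F)$ by applying $E_F$ to the $(x^n,x^n)$ entry.

By Lemma~\ref{lem:welldefined} and \eqref{eq:fixed}, the map $\gamma\mapsto\gamma|_x$ is a bijection of $G$ that fixes $F$ pointwise. So $\gamma|_x\in F$ if and only if $\gamma\in F$, in which case $\gamma\cdot x=x$ and $\gamma|_x=\gamma$. Therefore
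\[
\delta_{\gamma\cdot x,x}\,E_F(u_{\gamma|_x})=E_F(u_\gamma)\quad\text{for all }\gamma\in G.
\]
Together with \eqref{eq:refine}, this shows that $\Psi_{n+1}$ extends $\Psi_n$. The $\Psi_n$ therefore define a unital completely positive map on $\Phi(\OO)$, and its composition with $\Phi$ is the required map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank2}]
A Cuntz--Krieger $\Lambda$-family is the same as a pair of commuting representations of $\OO_9$ \cite{KP}. The relation for $u_{(g,1)}$ says that this unitary satisfies \eqref{eq:relations} with the first copy of $\OO_9$ and commutes with the second, and there is a symmetric statement for $u_{(1,h)}$. The two isomorphisms follow from the universal properties and the nuclearity of $\OO_9$. A minimal tensor product of simple $C^*$-algebras is simple, which gives (1).

For (2), suppose that $\OO\otimes_{\max}\OO$ is simple. Then it coincides with $\OO\otimes_{\min}\OO$. The map $\Psi\otimes\Psi$ is contractive for the maximal norms \cite[Section~3.5]{BO}. So each $c$ in the algebraic tensor product of $C^*(F)$ with itself satisfies
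\[
\|c\|_{C^*(F)\otimes_{\max}C^*(F)}\leq\|c\|_{\OO\otimes_{\max}\OO}=\|c\|_{\OO\otimes_{\min}\OO}=\|c\|_{C^*(F)\otimes_{\min}C^*(F)}.
\]
By Kirchberg's theorem \cite{Ki}, equality of the maximal and minimal norms on this tensor product is equivalent to a positive solution of the Connes embedding problem. This contradicts \cite{JNVWY}.
\end{proof}

\begin{remark}
The graph $\Lambda$ is $(G\times G)$-aperiodic in the sense of \cite{ABRW}. Indeed, $G\times G$ fixes every infinite path that begins with $(z,z)$, and two distinct shifts cannot agree on all such paths. By \cite[Theorem~14.2]{ABRW}, the algebra $\OO(G\times G,\Lambda)$ has a unique KMS$_1$-state for the preferred dynamics. This state must be $\phi\otimes\phi$, which factors through $\OO\otimes_{\min}\OO$, and so it is not faithful. Thus neither simplicity nor faithfulness of the equilibrium state passes from two finite-state actions to their product.
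\end{remark}

\end{document}
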